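\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{que}[thm]{Question}
\newtheorem{exe}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
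\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Birational maps of zero entropy]{Invariant fibrations for birational maps of zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we prove that a birational self-map of a complex projective variety preserves a nontrivial fibration if the degrees of its iterates are unbounded and grow subexponentially. This extends the fibration theorem of Gizatullin, Cantat and Diller--Favre from surfaces to every dimension, and it is new already for automorphisms. More precisely, when the first dynamical degree is $1$, some iterate is semiconjugate to a translation of $\G_a$, of $\G_m$ or of an abelian variety. As applications, a Cremona transformation of zero entropy preserves a nonconstant rational function up to an affine change, and a birational map of zero entropy of a simply connected Calabi--Yau manifold has a first integral. The proof uses a zero estimate, phrased with atomic measures for the constructible topology.
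\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth projective variety over $\C$ of dimension $d\geq 1$, and let $L$ be an ample divisor on $X$. For a dominant rational self-map $f$ of $X$, set
$$\deg_L(f):=(f^*L\cdot L^{d-1}),\qquad \la_1(f):=\lim_{n\to\infty}\deg_L(f^n)^{1/n}.$$
We say that $f$ has \emph{zero entropy} if $\la_1(f)=1$. Such a map is birational, since its topological degree is at most $\la_1(f)^d$.

Since the work of Bellon and Viallet \cite{BV}, zero entropy has served as a practical definition of integrability for discrete systems (see \cite{WGR}). On surfaces this is justified by the existence of invariant fibrations. The aim of this paper is to construct such fibrations in arbitrary dimension.

\subsection{Invariant fibrations}
\begin{defi}
A subgroup $\Gamma$ of $\Bir(X)$ is \emph{bounded} if $\deg_L$ is bounded on $\Gamma$. A \emph{factor} of $\Gamma$ is a dominant rational map $\pi:X\dashrightarrow Y$ such that $\pi^*\C(Y)$ is stable under $\Gamma$. Each $g\in\Gamma$ then induces $g_Y\in\Bir(Y)$ with $\pi\circ g=g_Y\circ\pi$. The factor is \emph{bounded} if the group $\{g_Y\mid g\in \Gamma\}$ is bounded. For a single map, these terms refer to the group it generates.
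\end{defi}

When $d=2$, an unbounded map of zero entropy preserves a fibration by curves of genus $0$ or $1$. This is due to Gizatullin \cite{Giz} and Cantat \cite{Can01} for automorphisms, and to Diller and Favre \cite{DF} in general. It leads to the following question.

\begin{que}\label{quegiz}
Assume that $f$ is unbounded and has zero entropy. Does $f$ have a factor $X\dashrightarrow Y$ with $0<\dim Y<d$?
\end{que}

To our knowledge, this was open for every $d\geq 3$, even when $f$ is an automorphism. The known general results on zero entropy are numerical. See \cite{LB19,DLOZ,HJ} for automorphisms and \cite{Can18,CX} for birational maps. Very recently, Hu \cite{Hu} proved that $\la_1(f)=1$ implies $\deg_L(f^n)=O(n^{2(d-1)})$.

For an automorphism, the natural approach is to normalize the classes $(f^n)^*L$ and to show that their nef limit is semiample. On a hyperk\"ahler manifold this is a case of the SYZ conjecture, for which see the recent preprints \cite{OAI,EM}. On a general Calabi--Yau manifold it is a case of the generalized abundance conjecture. We answer Question \ref{quegiz} by a method which does not use this limit class.

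\begin{thm}\label{thmgiz}
Let $f\in\Bir(X)$ be unbounded with $\la_1(f)=1$. Then $f$ has a bounded factor $\pi:X\dashrightarrow Y$ with irreducible general fibers and $0<\dim Y<d$.
\end{thm}

\subsection{First integrals}
A \emph{first integral} of $f$ is a nonconstant $\phi\in\C(X)$ with $\phi\circ f=\phi$. The next result says that a map of zero entropy always has a first integral or an ``angle variable''.

\begin{thm}\label{thmtrans}
Assume that $\la_1(f)=1$. Then there are $\ell\geq1$, a group $G$ which is $\G_a$, $\G_m$ or an abelian variety of positive dimension, a dominant rational map $\pi:X\dashrightarrow G$ and a translation $T$ of $G$ such that
$$\pi\circ f^{\ell}=T\circ\pi.$$
\end{thm}

\begin{exe}
Consider the maps $(x+1,xy)$ and $(2x,xy)$ of $\P^2$, and the map $(x+a,y+x)$ of $E\times E$, where $a$ is a non-torsion point of an elliptic curve $E$. They are unbounded, of zero entropy, and have no first integral. In each case one may take $\pi=x$.
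\end{exe}

\begin{cor}\label{corcremona}
Assume that $\la_1(f)=1$.
\begin{enumerate}
\item[(i)] If $H^1(X,\sO_X)=0$, for example if $X=\P^d$, there is a nonconstant $\phi\in\C(X)$ such that $\phi\circ f=\phi+1$ or $\phi\circ f=a\phi$ with $a\in\C^*$.
\item[(ii)] If $f$ is a polynomial automorphism of $\C^d$, there are a nonconstant polynomial $p$ and $a,b\in\C$ such that $p\circ f=ap+b$.
\end{enumerate}
\end{cor}

The following corollary applies to every simply connected projective manifold with trivial canonical bundle.

\begin{cor}\label{corcy}
Assume that $H^1(X,\sO_X)=0$ and $\kappa(X)\geq0$. Then every $f\in\Bir(X)$ with $\la_1(f)=1$ has a first integral. In particular, a birational self-map of $X$ with a Zariski dense orbit has $\la_1>1$.
\end{cor}

Bell and Ghioca \cite{BG} conjectured that a map of zero entropy has a first integral as soon as its proper invariant subvarieties have a Zariski dense union. We get the case where these subvarieties are finite.

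\begin{cor}\label{corper}
If $\la_1(f)=1$ and the periodic points of $f$ are Zariski dense, then $f$ has a first integral.
\end{cor}

\begin{rem}
Theorem \ref{thmtrans} does not assert complete integrability. When $T$ has infinite order, no iterate of $f$ preserves a general fiber of $\pi$, so the theorem cannot be applied again to the fibers. The discrete Painlev\'e equations \cite{Sak} are of this form.
\end{rem}

\subsection{Groups of birational maps}
Let $\Gamma\subseteq\Bir(X)$ be generated by a finite set $S$. We always assume that $\mathrm{id}\in S=S^{-1}$. We say that $\Gamma$ has \emph{subexponential degree growth} if
$$\lim_{n\to\infty}\ \max_{g\in S^n}\deg_L(g)^{1/n}=1.$$
All the results above follow from the next one.

\begin{thm}\label{thmgroup}
A finitely generated subgroup of $\Bir(X)$ with subexponential degree growth has a bounded factor of positive dimension.
\end{thm}

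\subsection{Relation to ergodic theory}
One step of our argument parallels Xie's proof of the weak dynamical Mordell--Lang theorem \cite[Section 5]{Xie}, which builds on work of Gignac \cite{Gig}. Let $|Y|$ be the set of scheme-theoretic points of a variety $Y$, with its constructible topology. Xie shows that a Radon measure on $|Y|$ is a sum of atoms. If the measure is invariant, its finitely many atoms of a given mass are permuted, so they are the generic points of periodic subvarieties. Hence an orbit which spends a positive proportion of its time in a fixed hypersurface is not Zariski dense.

We need this conclusion for a hypersurface which depends on the length of the orbit. Every finite set lies on a hypersurface, so some control is necessary. As in the height arguments of \cite{Xie}, it comes from global intersection numbers. Given a piece of orbit, we attach an atomic measure on $|Y|$ to the system of divisors which are very singular along it. B\'ezout's theorem bounds its mass, and the translates of a suitable atom all have mass bounded from below. So this atom is periodic (Proposition \ref{proatom}).

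Three further steps are needed to apply this proposition.
\begin{enumerate}
\item[(i)] Subexponential growth gives a polarization $A$ which is almost invariant under a large part of $\Gamma$, and for which the canonical class is small (Proposition \ref{propol}).
\item[(ii)] If the Seshadri constant of $A$ is small compared with $(A^d)^{1/d}$, then $\Gamma$ preserves a fibration (Proposition \ref{prothin}), and we use induction.
\item[(iii)] Otherwise an interpolation determinant gives a divisor on a power $X^r$ which is very singular along a long piece of orbit (Proposition \ref{prodet}). The exponent $r$ does not depend on the length of this piece.
\end{enumerate}
Several of our tools come from the theory of Seshadri constants and from transcendence theory. Their sources are indicated where they are used. The characteristic zero assumption is used in each step.

\subsection{Notation and Terminology}
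\begin{itemize}
\item A \emph{model} of $X$ is a smooth projective variety with a birational map to $X$. A \emph{divisor} is a $\Q$-divisor on some model, identified with its pullbacks to higher models. For $g\in\Bir(X)$, we form $g^*D$ on a model where $g$ is a morphism. So $g^*$ preserves nefness, volumes and intersection numbers. The canonical divisor depends on the model, which we always indicate.
\item We write $D\leq D'$ if $D'-D$ is $\Q$-linearly equivalent to an effective divisor. Intersection numbers of nef divisors are increasing for this relation.
\item A \emph{polarization} of a variety of dimension $e$ is a nef and big divisor $A$. We set $w(A):=(A^e)^{1/e}$.
\item Let $\bk\subseteq\C$ be a countable algebraically closed field over which a variety $Y$ is defined. A point of $Y(\C)$ is \emph{$\bk$-generic} if it lies in no proper closed subset defined over $\bk$. The group $\Aut(\C/\bk)$ acts transitively on these points. A birational map defined over $\bk$ is a local isomorphism at such a point, and sends it to a $\bk$-generic point.
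\item An irreducible subvariety $Z$ is \emph{mobile} if it contains a $\bk$-generic point. Such points are then Zariski dense in $Z$. Birational self-maps defined over $\bk$ act on mobile subvarieties by strict transform, preserving their dimension.
\end{itemize}

\section{Degrees and polarizations}

\subsection{Degrees and factors}
We recall two inequalities. Let $A$ be a polarization of $X$. If $B$ is nef, Siu's inequality \cite[Theorem 2.2.15]{Laz} says that
\begin{equation}\label{equsiu}
cA-B\text{ is big for every }c>d\,\frac{(B\cdot A^{d-1})}{(A^d)}.
\end{equation}
If $D$ is a big $\R$-divisor, Fujita's approximation theorem and the Khovanskii--Teissier inequality \cite[Theorems 11.4.4 and 1.6.1]{Laz} give
\begin{equation}\label{equkt}
(D\cdot A^{d-1})\geq\vol(D)^{1/d}\,w(A)^{d-1}.
\end{equation}
By \eqref{equsiu}, replacing $L$ by any other polarization changes $\deg_L$ by a bounded factor.

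\begin{lem}\label{lemfactor}
Let $\pi:X\dashrightarrow Y$ be a factor of $\Gamma$ with $b:=\dim Y\geq1$, and let $H$ be a polarization of $Y$. There is $C>0$ such that for every $g\in\Gamma$,
$$\deg_H(g_Y)\leq C\,(g^*\pi^*H\cdot L^{d-1})\leq C^2\deg_L(g).$$
If $b=d$, then $\Gamma$ is bounded if and only if the factor is bounded.
\end{lem}
\begin{proof}
We may assume that $\pi$ is a morphism. Let $F$ be a general fiber. Then $(L^{d-b}\cdot F)>0$ and
$$(L^{d-b}\cdot F)\deg_H(g_Y)=(g^*\pi^*H\cdot(\pi^*H)^{b-1}\cdot L^{d-b}).$$
Since $\pi^*H\leq cL$ for some $c$, we get both inequalities. If $b=d$, then $\pi^*H$ is a polarization and $\deg_{\pi^*H}(g)=\deg(\pi)\deg_H(g_Y)$.
\end{proof}

For cyclic groups, the following lemma is due to Bell, Moosa and Satriano \cite{BMS}.

\begin{lem}\label{lempower}
Let $\Gamma\subseteq\Bir(X)$ be countable. If the diagonal action of $\Gamma$ on some $X^r$ has a nonconstant invariant rational function $\phi$, then $\Gamma$ has a bounded factor of positive dimension.
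\end{lem}
\begin{proof}
Pick $\bk$ over which $X$, $\phi$ and all elements of $\Gamma$ are defined. We may assume that $\phi$ depends on the first variable. For every $\bk$-generic $a\in X^{r-1}$, the function $\phi_a:=\phi(\cdot,a)$ is nonconstant, and $\phi_a\circ g=\phi_{g^{-1}a}$ for $g\in\Gamma$. Write $\phi$ as a quotient of two sections of $(nL)^{\boxtimes r}$. Then $\phi_a^*\sO_{\P^1}(1)\leq nL$ for every such $a$.

The subfield of $\C(X)$ generated by all the $\phi_a$ is stable under $\Gamma$. It is generated by finitely many of them, say $\phi_{a_1},\dots,\phi_{a_l}$. These define a factor $\pi:X\dashrightarrow Y\subseteq(\P^1)^l$ of positive dimension. Let $H$ be the restriction of $\sO(1,\dots,1)$. Then
$$g^*\pi^*H=\sum_{i=1}^l\phi_{g^{-1}a_i}^*\sO_{\P^1}(1)\leq l\,nL$$
for every $g\in\Gamma$. We conclude by Lemma \ref{lemfactor}.
\end{proof}

\subsection{Almost invariant polarizations}
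We choose a polarization by maximizing a volume, as one does for John's ellipsoid. The constants in the next statement do not depend on $N$.

\begin{pro}\label{propol}
Assume that $X$ is not of general type and that $\Gamma=\langle S\rangle$ has subexponential degree growth. For every $N\geq1$, there are a model $W$ and an ample divisor $A$ on $W$ such that
\begin{enumerate}
\item[(i)] $g^*A\leq 8^dA$ for every $g\in S^N$;
\item[(ii)] $(K_W\cdot A^{d-1})\leq 2\,w(A)^{d-1}$.
\end{enumerate}
\end{pro}
\begin{proof}
Set $\Sigma:=S^N$. Let $\sC$ be the set of rational convex combinations of the polarizations $2^{-n}g^*L$, where $n\geq0$ and $g\in\Sigma^n$. For $M\in\sC$ and $g\in\Sigma$, we have $\frac12g^*M\in\sC$. By the growth assumption and \eqref{equsiu}, there is $C$ such that $M\leq CL$ for all $M\in\sC$.

For a divisor $M$ on a model $X'$ and a real number $u\geq0$, set
$$\psi(M,u):=\vol(M+uK_{X'})^{1/d}.$$
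Passing to a higher model adds an effective exceptional divisor to $K_{X'}$, so $\psi(M,u)$ does not depend on $X'$. For $M\in\sC$ we have $\psi(M,u)\leq\psi(CL,u)$. The right hand side is $o(u)$ as $u\to\infty$, because $\vol(K_X)=0$. Hence
$$\Phi:=\sup\{\psi(M,u)-u\mid M\in\sC,\ u\geq0\}$$
is finite. It is positive since $\psi(L,0)>0$.

Pick $M\in\sC$ such that the maximum of $u\mapsto\psi(M,u)-u$ is larger than $\Phi/2$. Let it be attained at $u_0$. Pick a rational number $u>u_0$ with $\psi(M,u)-u>\Phi/2$, and set $w:=\psi(M,u)$. Then $\psi(M,u_0)>0$ and
\begin{equation}\label{equmax}
u<w,\qquad\Phi<2w,\qquad w-\psi(M,u_0)\leq u-u_0.
\end{equation}

Let $X'$ be a model carrying $M$. Since $M$ is nef and big, $M/u\sim_{\Q}\Theta$ for a klt pair $(X',\Theta)$. A klt pair with $K_{X'}+\Theta$ big has a log canonical model $X'\dashrightarrow X_c$ \cite[Theorem 1.2]{BCHM}. Let $W$ be a model dominating $X'$ and $X_c$. Divisors of $W$ which are exceptional over $X'$ are exceptional over $X_c$. So
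$$M+uK_W\sim_{\Q}Q+E,$$
where $Q$ is the pullback of an ample divisor of $X_c$, and $E$ is effective and exceptional over $X_c$. In particular $w(Q)=w$ and $(E\cdot Q^{d-1})=0$. By \eqref{equkt} and \eqref{equmax},
\begin{align*}
(u-u_0)(K_W\cdot Q^{d-1})&=w^d-((M+u_0K_W)\cdot Q^{d-1})\\
&\leq(w-\psi(M,u_0))\,w^{d-1}\leq(u-u_0)\,w^{d-1}.
\end{align*}
So $(K_W\cdot Q^{d-1})\leq w^{d-1}$.

Let $g\in\Sigma$, and let $W'$ be a model above $W$ on which $g$ becomes a morphism to $W$. Both pullbacks of $K_W$ to $W'$ are $\leq K_{W'}$. Hence
$$Q+g^*Q\leq M+g^*M+2uK_{W'}.$$
The divisor $M':=\frac13M+\frac23\cdot\frac12g^*M$ belongs to $\sC$. Therefore
$$w(Q+g^*Q)\leq3\,\psi(M',2u/3)\leq3\Phi+2u<8w.$$
It follows that $d\,(g^*Q\cdot Q^{d-1})<8^d(Q^d)$. By \eqref{equsiu}, $8^dQ-g^*Q$ is big.

Since $\Sigma$ is finite and bigness is an open condition, we may take $A:=Q+\delta H$, where $H$ is ample on $W$ and $\delta>0$ is a small rational number.
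\end{proof}

\section{Base loci and atomic measures}
In this section, $Y$ is a smooth projective variety of dimension $e\geq 1$, $A$ is an ample divisor on $Y$, and $\Gamma=\langle S\rangle$ is a finitely generated subgroup of $\Bir(Y)$. They are all defined over $\bk$.

Set $w:=w(A)$. Let $\ep=\ep(A)$ be the Seshadri constant of $A$ at a $\bk$-generic point $y$, that is, the infimum of $(A\cdot C)/\mult_yC$ over the curves $C$ through $y$. It does not depend on $y$. By \cite[Proposition 5.1.9]{Laz}, every mobile subvariety $Z$ satisfies
\begin{equation}\label{equsesh}
(A^{\dim Z}\cdot Z)\geq\ep^{\dim Z}.
\end{equation}
In particular $0<\ep\leq w$.

\subsection{Base loci}
For a finite set $P\subseteq Y(\C)$ and $t>0$, let $|A|_{P,t}$ be the set of effective $\Q$-divisors $D\sim_{\Q}A$ on $Y$ with $\mult_pD\geq t$ for all $p\in P$. Let $B(P,t)$ be the intersection of their supports, with $B(P,t)=Y$ if there is no such divisor. This closed set contains $P$, and it increases with $P$ and with $t$.

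\begin{lem}\label{lemmove}
Let $g\in\Gamma$ satisfy $g^*A\leq cA$, and let $P$ consist of $\bk$-generic points. If $Z\subseteq B(P,t)$ is mobile, then $g(Z)\subseteq B(g(P),ct)$.
\end{lem}
\begin{proof}
On a model defined over $\bk$, write $cA-g^*A\sim_{\Q}E$ with $E$ effective and defined over $\bk$. Let $D\in|A|_{g(P),ct}$. The pushforward of $(g^*D+E)/c$ to $Y$ belongs to $|A|_{P,t}$, so it contains $Z$. A $\bk$-generic point $z\in Z$ is not on $E$. Hence $g(z)\in D$.
\end{proof}

The next lemma is a form of the differentiation lemma of Ein, K\"uchle and Lazarsfeld \cite{EKL}. We prove it with derivations of $\C$.

\begin{lem}\label{lemdiff}
Let $z\in B(P,t)$ be $\bk$-generic and let $u>0$. Then $\mult_zD\geq u$ for every $D\in|A|_{P,t+u}$.
\end{lem}
\begin{proof}
Write $mD=\mathrm{div}(s)$ with $s\in H^0(Y,mA)=H^0(Y_{\bk},mA)\otimes_{\bk}\C$. A $\bk$-derivation $\partial$ of $\C$ acts on this space through the second factor. In a local trivialization defined over $\bk$, it acts as a derivation of the local ring at any point $p\in Y(\C)$. By the Leibniz rule, it lowers the multiplicity at $p$ by at most one.

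Let $v_1,\dots,v_e$ be a transcendence basis of $\bk(Y)$ and set $a_i:=v_i(z)$. The $v_i-a_i$ are local coordinates at $z$. The $a_i$ are algebraically independent over $\bk$, so there are $\bk$-derivations $\partial_i$ of $\C$ with $\partial_ia_j=\delta_{ij}$. Set $n:=\mult_zs$ and write $s\equiv F(v-a)$ modulo $\fm_z^{n+1}$, where $F$ is a nonzero form of degree $n$. If $n\geq1$, then
$$\partial_is\equiv-\frac{\partial F}{\partial v_i}(v-a)\pmod{\fm_z^{n}},$$
so some $\partial_is$ has multiplicity exactly $n-1$ at $z$.

After $n$ such steps we get $s'\in H^0(Y,mA)$ with $s'(z)\neq0$ and $\mult_ps'\geq m(t+u)-n$ for all $p\in P$. If $n\leq mu$, then $\mathrm{div}(s')/m\in|A|_{P,t}$, which contradicts $z\in B(P,t)$.
\end{proof}

Assume that $B(P,t)\neq Y$. For an irreducible component $Z$ of $B(P,t)$, let $\eta_Z\in|Y|$ be its scheme-theoretic generic point, and let $a(Z)$ be the infimum of $\mult_ZD$ for $D\in|A|_{P,t}$. We define an atomic measure on $|Y|$ by
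$$\nu_{P,t}:=\frac1{(A^e)}\sum_Za(Z)^{\codim Z}\,(A^{\dim Z}\cdot Z)\,\delta_{\eta_Z}.$$

\begin{lem}\label{lemmass}
For every $j$, the atoms $\eta_Z$ of $\nu_{P,t}$ with $\dim Z=j$ have total mass at most $1$.
\end{lem}
\begin{proof}
By noetherianity, there is $m$ such that $mA$ is very ample and $B(P,t)$ is the base locus of the linear system of members of $|mA|$ with multiplicity at least $mt$ on $P$. Let $D_1,\dots,D_{e-j}$ be general in this system. They meet properly outside $B(P,t)$. So each $j$-dimensional component $Z$ of $B(P,t)$ is an irreducible component of $\bigcap_iD_i$. Its intersection multiplicity is at least $(m\,a(Z))^{e-j}$. The refined B\'ezout theorem \cite[Theorem 12.3]{Ful} bounds the total degree of the proper components, counted with multiplicities, and gives
$$\sum_Z(m\,a(Z))^{e-j}\,((mA)^j\cdot Z)\leq((mA)^e).\qedhere$$
\end{proof}

\begin{rem}\label{remhilb}
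Suppose that to each $\bk$-generic $y$ we attach a closed subset $Z(y)\neq Y$ containing $y$, compatibly with $\Aut(\C/\bk)$. The Hilbert point of the reduced scheme $Z(y)$ is fixed by $\Aut(\C/\bk(y))$, so it is defined over $\bk(y)\simeq\bk(Y)$. This gives a dominant rational map $\pi:Y\dashrightarrow T$ over $\bk$ such that, for $\bk$-generic $y$ and $y'$, we have $\pi(y)=\pi(y')$ if and only if $Z(y)=Z(y')$. Since $Z(y)$ is not defined over $\bk$, we have $\dim T\geq1$.
\end{rem}

\subsection{Small Seshadri constants}
The fact that a small Seshadri constant at a very general point forces a fibration goes back to Nakamaye \cite{Nak} and Hwang--Keum \cite{HK}. See also \cite{AI}. We need an equivariant version.

\begin{pro}\label{prothin}
Let $c\geq1$ be an integer with $g^*A\leq cA$ for all $g\in S$. If $w>2(c+1)^e\ep$, then $\Gamma$ has a factor $Y\dashrightarrow T$ with $0<\dim T<e$.
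\end{pro}
\begin{proof}
For $\bk$-generic $y$, the local dimension $j(t):=\dim_yB(y,t)$ does not depend on $y$, and it increases with $t$. If $t>\ep$, some curve $C$ through $y$ has $(A\cdot C)<t\mult_yC$. It lies in $B(y,t)$, so $j(t)\geq1$. If $t<w$, a count of dimensions gives $|A|_{y,t}\neq\emptyset$, so $j(t)\leq e-1$. Consider the $e$ numbers $2(c+1)^i\ep$ with $0\leq i<e$. We find $t$ such that
$$j:=j(t)=j((c+1)t)\in\{1,\dots,e-1\}.$$

Let $\sZ(y)$ be the set of $j$-dimensional irreducible subvarieties of $B(y,ct)$ through $y$. Pick $Z\in\sZ(y)$ contained in $B(y,t)$. It is a component of $B(y,(c+1)t)$. Let $z\in Z$ be a $\bk$-generic point which lies on no other component. Lemma \ref{lemdiff} gives $|A|_{y,(c+1)t}\subseteq|A|_{z,ct}$, hence
$$B(z,ct)\subseteq B(y,(c+1)t).$$
So $\sZ(z)=\{Z\}$. Since $\Aut(\C/\bk)$ is transitive on $\bk$-generic points, $\sZ(y)$ has a single element $Z(y)$ for every $\bk$-generic $y$. We have also shown that $Z(y)\subseteq B(y,t)$, and that $Z(z)=Z(y)$ for a Zariski dense set of $z\in Z(y)$. Thus the map $\pi:Y\dashrightarrow T$ of Remark \ref{remhilb} contracts $Z(y)$, and $0<\dim T<e$.

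Let $g\in S$. By Lemma \ref{lemmove}, $g(Z(y))\subseteq B(g(y),ct)$, so $g(Z(y))=Z(g(y))$. Hence every element of $\Aut(\C/\bk)$ which fixes $\pi(y)$ also fixes $\pi(g(y))$. This means that $g^*\pi^*\bk(T)\subseteq\pi^*\bk(T)$. So $\pi$ is a factor.
\end{proof}

\subsection{Periodic atoms}
We now prove an analogue of the weak dynamical Mordell--Lang theorem. The increasing chain of base loci in the proof is borrowed from the zero estimates on algebraic groups of Masser--W\"ustholz \cite{MW} and Philippon \cite{Phi}.

\begin{pro}\label{proatom}
Let $c\geq2$ be an integer and set $N=N(e,c):=2e\,c^{(2e+1)e}$. Assume that
\begin{enumerate}
\item[(i)] $w\leq c\ep$;
\item[(ii)] $g^*A\leq cA$ for every $g\in S^N$;
\item[(iii)] $|A|_{S^Ny,\,w/c}\neq\emptyset$ for some $\bk$-generic point $y$.
\end{enumerate}
Then $\Gamma$ has a nonconstant invariant rational function on $Y$.
\end{pro}
\begin{proof}
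Set $N_0:=c^{(2e+1)e}$ and $\Sigma:=S^{N_0}$. For $0\leq i\leq2e$, set
$$P_i:=\Sigma^iy,\qquad t_i:=c^{\,i-2e-1}w,\qquad B_i:=B(P_i,t_i).$$
By (iii), we have $y\in B_0\subseteq\dots\subseteq B_{2e}\neq Y$. Let $j_i$ be the largest dimension of an irreducible subvariety of $B_i$ which meets the orbit $\Gamma y$. The $e+1$ numbers $j_0\leq j_2\leq\dots\leq j_{2e}$ lie in $\{0,\dots,e-1\}$. So $j:=j_i=j_{i+2}$ for some $i$. Pick an irreducible $Z\subseteq B_i$ of dimension $j$ which meets $\Gamma y$. It is mobile.

Let $g\in\Sigma$. By Lemma \ref{lemmove}, $g(Z)\subseteq B_{i+1}$. Since $g(Z)$ meets $\Gamma y$ and has dimension $j_{i+2}$, it is an irreducible component of $B_{i+2}$. Apply Lemma \ref{lemdiff} to the $\bk$-generic points of $g(Z)\subseteq B_{i+1}$. It shows that every member of $|A|_{P_{i+2},t_{i+2}}$ has multiplicity at least $t_{i+2}-t_{i+1}\geq t_0$ along $g(Z)$. By \eqref{equsesh} and (i),
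$$\nu_{P_{i+2},t_{i+2}}(\{\eta_{g(Z)}\})\geq(t_0/w)^{e-j}(\ep/w)^j\geq1/N_0.$$
By Lemma \ref{lemmass}, the set $\Sigma Z:=\{g(Z)\mid g\in\Sigma\}$ has at most $N_0$ elements.

Hence two consecutive terms of the chain $\{Z\}\subseteq SZ\subseteq\dots\subseteq S^{N_0}Z$ are equal. So the $\Gamma$-orbit of $Z$ is finite. Its union is a proper closed subset which contains $\Gamma y$. Thus $\overline{\Gamma y}\neq Y$ for one, hence for every, $\bk$-generic point $y$. Remark \ref{remhilb}, applied to $y\mapsto\overline{\Gamma y}$, gives a nonconstant $\Gamma$-invariant rational map.
\end{proof}

\section{Interpolation determinants}
In this section, $A$ is an ample divisor on $X$, and both are defined over $\bk$. Set $w:=w(A)$ and $\ep:=\ep(A)$. We fix an integer $c\geq2$ and assume that
\begin{equation}\label{equthick}
w\leq c\ep,\qquad(K_X\cdot A^{d-1})\leq c\,w^{d-1}.
\end{equation}
Let $\Sigma\subseteq\Bir(X)$ be a finite set of maps defined over $\bk$, with $g^*A\leq cA$ for all $g\in\Sigma$. On $X^r$, set $A_r:=\sum_{i=1}^rp_i^*A$, where the $p_i$ are the projections.

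\begin{pro}\label{prodet}
There are positive integers $r$ and $c'$, depending only on $d$ and $c$, such that $|A_r|_{\Sigma x,\,w/c'}\neq\emptyset$ for every $\bk$-generic point $x\in X^r$.
\end{pro}

Below, $m$ is a sufficiently large and divisible integer, which may depend on all the data. By \cite[Theorem 5.1.17]{Laz}, the largest $n$ such that $mA$ separates $n$-jets at a $\bk$-generic point satisfies
\begin{equation}\label{equjets}
n/m\to\ep\quad\text{as }m\to\infty.
\end{equation}

We use the following computation twice. Let $M$ be a line bundle and $\sE$ a vector bundle of rank $\rho$. If a vector bundle $J$ has a filtration with graded pieces $M\otimes\Sym^i\sE$ for $0\leq i\leq n$, then
\begin{equation}\label{equdet}
\det J\sim_{\Q}\rank(J)\Bigl(M+\frac n{\rho+1}\det\sE\Bigr).
\end{equation}
Indeed, the monomials of degree at most $n$ in $\rho$ variables have average degree $n/(\rho+1)$ in each variable.

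\subsection{Slopes of the cotangent bundle}
For a torsion-free sheaf $\sE$, set $\deg\sE:=(c_1(\sE)\cdot A^{d-1})$ and $\mu(\sE):=\deg\sE/\rank\sE$. Let $\mu_{\max}(\sE)$ be the largest slope of a nonzero subsheaf. In characteristic zero, tensor operations preserve semistability \cite[Section 3.2]{HL}. The following estimate is in the spirit of Miyaoka's work on foliations of positive slope \cite{Miy}.

\begin{lem}\label{lemslope}
We have $\mu_{\max}(\Omega_X)\leq2dc\,w^{d-1}$.
\end{lem}
\begin{proof}
We first show that $\mu_{\max}(T_X)\leq2c\,w^{d-1}$. Let $\sF\subseteq T_X$ be the maximal destabilizing subsheaf and $\rho$ its rank. We may assume that $\mu(\sF)>0$. Modulo torsion, $\bigwedge^2\sF$ is zero or semistable of slope $2\mu(\sF)$, while the subsheaves of $T_X/\sF$ have slope less than $\mu(\sF)$. So the map $\bigwedge^2\sF\to T_X/\sF$ induced by the Lie bracket vanishes. Hence $\sF$ is a regular foliation on an open set $X^{\circ}$ whose complement has codimension at least two.

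Let $J$ be the holomorphic vector bundle on $X^{\circ}$ of $n$-jets of sections of $mA$ along the leaves. Its graded pieces are $\sO(mA)\otimes\Sym^i\sF^{\vee}$ for $0\leq i\leq n$. If $mA$ separates $n$-jets at a point of $X^{\circ}$, then $J$ is generated there by global sections. So $\det J$ has a nonzero section, which extends to $X$ by Hartogs' theorem. Intersecting \eqref{equdet} with $A^{d-1}$, we get
$$mw^d\geq\frac{n\rho}{\rho+1}\,\mu(\sF)\geq\frac n2\,\mu(\sF).$$
By \eqref{equjets} and \eqref{equthick}, $\mu(\sF)\leq2w^d/\ep\leq2c\,w^{d-1}$.

Now let $\sG\subseteq\Omega_X$ be a nonzero saturated subsheaf. Then $(\Omega_X/\sG)^{\vee}$ is a subsheaf of $T_X$ of rank at most $d-1$. So
$$\deg\sG=(K_X\cdot A^{d-1})+\deg(\Omega_X/\sG)^{\vee}\leq(c+2c(d-1))\,w^{d-1},$$
which proves the lemma.
\end{proof}

\subsection{Sections vanishing along a graph}
Set $c_1:=1+c+2dc$ and
$$V_m:=H^0(X\times X,mA\boxtimes mA)=H^0(X,mA)^{\otimes2}.$$

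\begin{lem}\label{lemgraph}
Let $g\in\Sigma$ and let $n$ be an integer with $1\leq n\leq mw$. The sections which vanish to order at least $n$ along the graph of $g$ form a subspace of $V_m$ of codimension at most $2(c_1mwn)^d$.
\end{lem}
\begin{proof}
Pick a nonzero section $\sigma$ of $m(cA-g^*A)$. The formula $s(x,y)\mapsto\sigma(y)\,s(x,g(y))$ embeds $V_m$ in $H^0(X\times X,mA\boxtimes mcA)$. It transforms the order along the graph into the order along the diagonal. The conormal bundle of the diagonal is $\Omega_X$. So the codimension is at most
$$\sum_{j<n}h^0(X,\sE_j),\qquad\sE_j:=\Sym^j\Omega_X\otimes\sO(m(1+c)A).$$
Since $\sum_{j<n}\rank\sE_j\leq n^d$, it suffices to show that
\begin{equation}\label{equhzero}
h^0(X,\sE_j)\leq2(c_1mw)^d\rank\sE_j\quad\text{for }j<n.
\end{equation}

We follow the usual proof of the Le Potier--Simpson estimate. By Flenner's restriction theorem \cite[Theorem 7.1.1]{HL}, there are an integer $a$ and a smooth complete intersection curve $C$ of $d-1$ members of $|aA|$ such that the Harder--Narasimhan filtration of $\Omega_X$ restricts to that of $\Omega_X|_C$. If $d=1$, take $C=X$. The choice of $a$ and $C$ is independent of $m$. By Lemma \ref{lemslope} and $j\leq mw$,
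$$\mu_{\max}(\sE_j|_C)\leq\mu_0:=c_1m\,a^{d-1}w^d.$$

Filter $H^0(X,\sE_j)$ by the order of vanishing along $C$. Let $I$ be the ideal of $C$. Then $I^i/I^{i+1}$ is a sum of copies of $\sO_C(-iaA)$, one for each monomial of degree $i$ in $d-1$ variables. The line bundle $\sO_C(aA)$ has degree $a^dw^d$. Hence $\sE_j|_C(-iaA)$ has no nonzero section if $i>c_1m/a$. For every $i\geq 0$, its space of sections has dimension at most $(\mu_0+1)\rank\sE_j$, because a nonzero section cannot vanish to order greater than $\mu_0$ at a point. Therefore
$$h^0(X,\sE_j)\leq(c_1m/a+1)^{d-1}(\mu_0+1)\rank\sE_j.$$
As $(c_1m/a)^{d-1}\mu_0=(c_1mw)^d$, this gives \eqref{equhzero} for large $m$.
\end{proof}

\subsection{Jets at several points}
The next lemma is a version of a known comparison between one-point and multipoint Seshadri constants (see \cite{RR}).

\begin{lem}\label{lemgrid}
Fix $q\geq1$ and set $n:=\lfloor m\ep/(2dq)\rfloor$. There are $q^{2d}$ distinct points of $X\times X$ at which $V_m$ separates $(n-1)$-jets simultaneously.
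\end{lem}
\begin{proof}
By \eqref{equjets}, $mA$ separates jets of order $dqn$ at some point of $X$. Take local analytic coordinates $v$ centered at this point, and trivialize $\sO(mA)$. For $\alpha\in\{0,\dots,qn-1\}^d$, pick a section $s_\alpha=v^\alpha+O(|v|^{dqn})$. As $\tau\to0$, the functions $\tau^{-|\alpha|}s_\alpha(\tau v)$ converge to $v^\alpha$ locally uniformly on $\C^d$.

The $v^\alpha$ form a basis of $\C[v]/(p(v_1)^n,\dots,p(v_d)^n)$, where $p(z):=\prod_{i=1}^q(z-i)$. So they separate $(n-1)$-jets on the grid $\{1,\dots,q\}^d$. Hence, for small $\tau\neq 0$, the $s_\alpha$ separate $(n-1)$-jets on the set $F:=\tau\{1,\dots,q\}^d\subseteq X$. Taking tensor products, $V_m$ separates $(n-1)$-jets on $F\times F$.
\end{proof}

\subsection{The determinant}
We use the method of interpolation determinants of Laurent \cite{Lau}.

\begin{proof}[Proof of Proposition \ref{prodet}]
Let $q$ be the least integer with $q^d\geq4\,(2d)!\,(8dcc_1)^d$, and set $r:=q^{2d}$. These numbers depend only on $d$ and $c$. Let $n$ be as in Lemma \ref{lemgrid}. For large $m$,
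\begin{equation}\label{equn}
2n\leq mw\leq4dcq\,n.
\end{equation}
Let $J$ be the bundle of $(n-1)$-jets of $mA\boxtimes mA$ on $X\times X$. Its rank $R_0$ is at least $n^{2d}/(2d)!$. Set $R:=rR_0$. By \eqref{equn} and the choice of $q$,
\begin{equation}\label{equhalf}
2(2c_1mwn)^d\leq2(8dcc_1q)^dn^{2d}\leq R/2.
\end{equation}
By \eqref{equdet}, $\det J=\sN\boxtimes\sN$ for a line bundle $\sN$ on $X$ with
$$\sN\sim_{\Q}R_0\Bigl(mA+\frac{n-1}{2d+1}K_X\Bigr).$$

By Lemma \ref{lemgrid}, we can extract from a $\bk$-basis of $V_m$ sections $s_1,\dots,s_R$ whose jets at some $r$ points are linearly independent. The determinant of their jets at $r$ variable points is a nonzero section $\Delta$ of $(\det J)^{\boxtimes r}$ on $(X\times X)^r=X^r\times X^r$. It is defined over $\bk$. In local coordinates,
$$\Delta(x,y)=\det\bigl(\partial^\alpha s_j(x_i,y_i)\bigr),$$
where the rows are indexed by the pairs $(i,\alpha)$ with $1\leq i\leq r$ and $|\alpha|<n$, and the columns by $j$. Fix a $\bk$-generic $x\in X^r$. Then $\Delta_x:=\Delta(x,\cdot)$ is a nonzero element of $H^0(X^r,\sN^{\boxtimes r})=H^0(X,\sN)^{\otimes r}$.

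Let $g\in\Sigma$. A change of basis in the span of the $s_j$ multiplies $\Delta$ by a nonzero constant. So by Lemma \ref{lemgraph} and \eqref{equhalf}, we may assume that at least $R/2$ of the $s_j$ vanish to order at least $2n$ along the graph of $g$. Every entry of the corresponding columns vanishes to order at least $n$ at the point $(x,g(x))$. Hence
\begin{equation}\label{equmult}
\mult_{g(x)}\Delta_x\geq nR/2\quad\text{for every }g\in\Sigma.
\end{equation}

It remains to replace $\sN$ by a multiple of $A$. On a model $X'\to X$ defined over $\bk$, write $|\sN|=|M|+F$, where $|M|$ is base point free and $F$ is the fixed part. By \eqref{equthick} and \eqref{equn},
$$(M\cdot A^{d-1})\leq(\sN\cdot A^{d-1})\leq(1+c)R_0m\,w^d.$$
Set $c_2:=d(1+c)+1$. By \eqref{equsiu}, $c_2R_0mA-M\sim_{\Q}F'$ with $F'$ effective and defined over $\bk$. The divisor
$$D:=\frac1{c_2R_0m}\Bigl(\mathrm{div}(\Delta_x)+\sum_{i=1}^rp_i^*(F'-F)\Bigr)$$
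on $(X')^r$ is effective and $\Q$-linearly equivalent to $A_r$. The points $g(x)$ are $\bk$-generic, so they avoid all $p_i^*F$ and $p_i^*F'$. By \eqref{equmult} and \eqref{equn},
$$\mult_{g(x)}D\geq\frac{nr}{2c_2m}\geq\frac w{8dcc_2q}.$$
We push $D$ forward to $X^r$ and take $c':=8dcc_2q$.
\end{proof}

\section{Proof of Theorem \ref{thmgroup}}
Let $\Gamma=\langle S\rangle$ have subexponential degree growth. We argue by induction on $d$. If $X$ is of general type, then $\Bir(X)$ is finite and the identity of $X$ is a bounded factor. From now on, $X$ is not of general type.

\subsection{Choice of the polarization}
We choose the constants first. Set $c:=2(8^d+1)^d$. Let $r$ and $c'$ be given by Proposition \ref{prodet} for $d$ and $c$. Set
$$c'':=r\max\{c,c'\},\qquad N:=N(rd,c''),$$
with the notation of Proposition \ref{proatom}. All these numbers depend only on $d$.

Now apply Proposition \ref{propol} with this $N$, and replace $X$ by the model $W$. We get an ample divisor $A$ on $X$ such that
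$$g^*A\leq8^dA\ \text{ for }g\in S^N,\qquad(K_X\cdot A^{d-1})\leq2\,w(A)^{d-1}.$$
Pick $\bk$ over which $X$, $A$ and the elements of $S$ are defined. Set $w:=w(A)$ and $\ep:=\ep(A)$.

\subsection{The case $w>c\ep$}
This case does not occur when $d=1$, since then $w=\ep$. By Proposition \ref{prothin}, applied with the constant $8^d$, there is a factor $X\dashrightarrow T$ with $0<\dim T<d$. By Lemma \ref{lemfactor}, the image of $\Gamma$ in $\Bir(T)$ has subexponential degree growth. By induction it has a bounded factor of positive dimension. This is also a bounded factor of $\Gamma$.

\subsection{The case $w\leq c\ep$}
Now \eqref{equthick} holds. We check the assumptions of Proposition \ref{proatom} for the diagonal action of $\Gamma$ on $(X^r,A_r)$, with the constant $c''$.

We have $(A_r^{rd})=\frac{(rd)!}{(d!)^r}\,w^{rd}$, so $w(A_r)\leq rw$. Let $x\in X^r$ be $\bk$-generic, and let $C$ be an irreducible curve through $x$. Pick $i$ such that $p_i$ does not contract $C$. Then
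$$(A_r\cdot C)\geq(A\cdot p_{i*}C)\geq\ep\mult_{x_i}(p_{i*}C)\geq\ep\mult_xC.$$
So $\ep(A_r)\geq\ep$, and $w(A_r)\leq c''\ep(A_r)$. This is assumption (i).

For $g\in S^N$ we have $g^*A_r\leq8^dA_r\leq c''A_r$. This is assumption (ii).

Proposition \ref{prodet} with $\Sigma=S^N$ gives an effective divisor $D\sim_{\Q}A_r$ whose multiplicity at each point of $S^Nx$ is at least $w/c'\geq w(A_r)/c''$. This is assumption (iii).

By Proposition \ref{proatom}, $\Gamma$ has a nonconstant invariant rational function on $X^r$. By Lemma \ref{lempower}, $\Gamma$ has a bounded factor of positive dimension. \qed

\section{Invariant fibrations and first integrals}
Let $f\in\Bir(X)$ with $\la_1(f)=1$. By \eqref{equsiu}, there is $C>0$ such that
$$\deg_L(f^{-n})=(L\cdot((f^n)^*L)^{d-1})\leq C\deg_L(f^n)^{d-1}$$
for all $n\geq0$. So $\langle f\rangle$ has subexponential degree growth. By Theorem \ref{thmgroup}, $f$ has a bounded factor $X\dashrightarrow Y$ with $\dim Y\geq1$.

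\subsection{Fibrations and translations}
\begin{proof}[Proof of Theorem \ref{thmgiz}]
Since $f$ is unbounded, Lemma \ref{lemfactor} shows that $\dim Y<d$. The algebraic closure of $\C(Y)$ in $\C(X)$ is stable under $f$. It defines a factor of the same dimension whose general fibers are irreducible. This factor is generically finite over $Y$, so it is bounded by Lemma \ref{lemfactor}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmtrans}]
By Weil's regularization theorem (\cite{Wei}, see \cite[Section 2]{Can14}), a bounded group of birational maps is birationally conjugate to a subgroup of an algebraic group of automorphisms of a projective variety. So we may assume that $f_Y$ lies in an algebraic subgroup of $\Aut(Y)$. Let $G_0$ be the identity component of the Zariski closure of $\langle f_Y\rangle$. It is commutative, and it contains $f_Y^{\ell}$ for some $\ell\geq1$.

If $G_0$ has no dense orbit in $Y$, then it has a nonconstant invariant rational function by Rosenlicht's theorem. We take $G=\G_a$ and $T=\mathrm{id}$.

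Otherwise, since $G_0$ is commutative and acts faithfully, the dense orbit is isomorphic to $G_0$, and $f_Y^{\ell}$ acts on it by a translation. By Chevalley's theorem, either $G_0$ has a nonzero abelian variety as a quotient, or $G_0\simeq\G_a^s\times\G_m^t$ with $s+t\geq1$. In both cases a quotient of $G_0$ has the required form.
\end{proof}

\subsection{First integrals}
\begin{proof}[Proof of Corollary \ref{corcremona}]
If $H^1(X,\sO_X)=0$, then $G$ in Theorem \ref{thmtrans} is $\G_a$ or $\G_m$. So $\pi$ is a nonconstant rational function, and the span $V$ of $1,\pi,\pi\circ f,\dots,\pi\circ f^{\ell-1}$ is stable under $f^*$. An eigenvector of $f^*$ on $V/\C$ gives a nonconstant $\phi$ with $\phi\circ f=a\phi+b$ and $a\neq0$. An affine change of $\phi$ gives (i).

For (ii), write $\phi=p_1/p_2$ with coprime polynomials. Both sides of
$$\frac{p_1\circ f}{p_2\circ f}=\frac{ap_1+bp_2}{p_2}$$
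are in lowest terms, so $p_2\circ f\in\C^*p_2$. We take $p=p_2$ if $p_2$ is nonconstant, and $p=\phi$ otherwise.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corcy}]
We use an argument of Lo Bianco \cite{LB17}. Let $\phi$ be as in Corollary \ref{corcremona} (i). Pick $n\geq 1$ and an eigenvector $\omega$ of $f^*$ on $H^0(X,nK_X)$. Choose a finitely generated field over which $X$, $f$, $\phi$, $\omega$ and a point of $X$ are defined. For any embedding of it in a local field $K$, the density $|\omega|_K^{1/n}$ defines a finite nonzero measure on $X(K)$, which gives no mass to proper subvarieties. The map $f$ multiplies this measure by a constant, and the constant is $1$ by comparison of total masses. So Poincar\'e's recurrence theorem applies.

Taking $K=\C$, recurrence excludes $\phi\circ f=\phi+1$. So $\phi\circ f=a\phi$. If $a$ is not a root of unity, then by \cite[Lemma 4.1]{Tit} we may choose the embedding with $|a|_K\neq1$. This again contradicts recurrence. Hence $a$ is a root of unity, and a power of $\phi$ is a first integral.
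\end{proof}

\begin{proof}[Proof of Corollary \ref{corper}]
Keep the notation of Theorem \ref{thmtrans}. Some periodic point of $f$ lies in the domain of $\pi$, and its image is periodic for $T$. So $T$ has finite order, and some iterate $f^n$ has a first integral $\phi$. The elementary symmetric functions of $\phi,\phi\circ f,\dots,\phi\circ f^{n-1}$ are invariant under $f$. They are not all constant, since $\phi$ is not.
\end{proof}

\end{document}
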